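\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\RH}{\mathcal{R}_{\cH}}
\newcommand{\Dh}{D_0^{1/2}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
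\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

\title[Square roots of H\"ormander operators]{The Kato square root problem and $L^p$ bounds for Riesz transforms of H\"ormander operators with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Kato square root problem for H\"ormander operators $X_0+\sum X_i^*a_{ij}X_j$ with a volume-preserving drift and bounded, measurable, accretive complex coefficients, both on graded groups and for arbitrary bracket-generating vector fields on closed manifolds. The domain of the square root consists of the functions with one derivative along $X_1,\dots,X_m$ and half a derivative along the drift. We then determine, up to the endpoint, the exponents $1<p\le2$ for which the Riesz transform is bounded on $L^p$. For real coefficients the full Riesz transform, including its non-local component, is of weak type $(1,1)$, with a bound that is an absolute multiple of its $L^2$ norm. For parabolic operators this answers a question of Baadi, Egert and Kosmala.
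\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A square root estimate says that the functional calculus of a second-order operator $\cH$ recovers the first-order derivatives $\D$ from which $\cH$ is built, however rough its coefficients are. On $L^2$ this is Kato's problem. On $L^p$ it is the question whether the Riesz transform
\[
\RH=\D\cH^{-1/2}
\]
is bounded.

This paper treats both questions for H\"ormander operators
\[
\cH u=X_0u+\sum_{i,j=1}^mX_i^*(a_{ij}X_ju).
\]
The smooth real vector fields $X_0,\dots,X_m$ live on a manifold $M$ with a measure $\mu$. The matrix $A=(a_{ij})$ is complex, measurable, and satisfies
\begin{equation}\label{eq:ell}
|A(x)\xi|\le a_1|\xi|,\qquad \Re\bigl(A(x)\xi\cdot\bar\xi\bigr)\ge a_0|\xi|^2\qquad(x\in M,\ \xi\in\C^m)
\end{equation}
for some $a_0,a_1>0$. The drift counts as a derivative of order two, so the natural gradient is
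\[
\D=(X_1,\dots,X_m,\Dh),\qquad \Dh:=|X_0|^{1/2}.
\]
We work in either of two settings.
\begin{enumerate}
\item[(G)] $M$ is a connected, simply connected Lie group with graded Lie algebra $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ and Haar measure $\mu$. The left-invariant fields $X_1,\dots,X_m\in\mathfrak g_1$ and $X_0\in\mathfrak g_2$ generate $\mathfrak g$.
\item[(C)] $M$ is a closed connected manifold with a smooth positive density $\mu$. The fields $X_0,\dots,X_m$ and their iterated brackets span every tangent space, and the flow of $X_0$ preserves $\mu$.
\end{enumerate}
Setting (G) contains the parabolic operators $\partial_t-\Div_x(A\nabla_x)$, their analogues on Carnot groups, and the Kolmogorov operators
\[
\partial_t+x_1\cdot\nabla_{x_2}+\dots+x_{k-1}\cdot\nabla_{x_k}-\Div_{x_1}(A\nabla_{x_1}),
\]
among which $k=2$ is the kinetic Fokker--Planck operator. Setting (C) contains the geodesic flow on a unit sphere bundle coupled to diffusion in the fibres. It also contains shear flows $b(y)\partial_x-\partial_y(a\,\partial_y)$ on the torus, if $b$ has no zero of infinite order. No regularity of the bracket structure is assumed in (C).

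\subsection{History}

Kato's problem for elliptic operators on $\R^n$ was solved in \cite{AHLMT}. Subelliptic operators without drift on Lie groups were treated in \cite{BtEM}. In the presence of a drift that is needed for the bracket condition, we know of results for rough coefficients in only two geometries. The parabolic estimate is due to Nystr\"om \cite{N16} for time-independent coefficients and to Auscher, Egert and Nystr\"om \cite{AEN} in general; see \cite{AtEN} for a second proof that allows weights. Very recently, Nystr\"om \cite{N26} proved the kinetic estimate on $L^2$.

For elliptic operators with complex coefficients, the $L^p$ theory is confined to a range of exponents governed by the semigroup or the resolvents \cite{BK,HM,Aus,AE}. Baadi, Egert and Kosmala \cite{BEK} found the corresponding range $p\le2$ for parabolic operators, and Baadi \cite{Baa} considered degenerate coefficients. For real coefficients, \cite{BEK} contains the weak type $(1,1)$ bound for $\nabla_x\cH^{-1/2}$. The same bound for the half-order time derivative is the first open problem listed there.

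Ouyang, Spector and Stockdale \cite{OSS} replaced the Calder\'on--Zygmund decomposition by an obstacle problem and obtained a dimension-free weak type bound for the classical Riesz transform. Their method has been extended to manifolds and to elliptic operators with real coefficients \cite{CJLL,Ouh}, where it exploits the locality of the gradient. Ratios of commuting non-local generators are studied in \cite{BSD}.

\subsection{Main ideas and contributions}

The parabolic theory uses three features of $\partial_t-\Delta_x$ that a general H\"ormander operator lacks.

The first is that the Hilbert transform in time commutes with $\nabla_x$. This gives Kaplan's hidden coercivity \cite{Kap}. In the kinetic case, \cite{N26} constructs a substitute by Fourier analysis. We use the polar decomposition $\cH_0=U\Lambda^2$ of the operator with $A=\mathrm{Id}$. The Rothschild--Stein estimates show that $\|\Lambda u\|_2\simeq\|\D u\|_2$ and that $U$ plays the role of the Hilbert transform. The spectral resolution of $\Lambda$ also supplies the Littlewood--Paley theory, as that of a Rockland operator does in \cite{N26}.

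The second is the existence of affine functions, from which the test functions in the $T(b)$ argument are built. For general vector fields, a constant vector need not be close to any gradient on a given ball. Following an idea from the first-order theory \cite{AKM}, we test with vector fields that are not gradients.

The third is the product structure of space-time. The kernel of $\Dh$ lives on an integral curve of $X_0$ and decays too slowly for the usual $L^2$ off-diagonal arguments. In \cite{BEK} this is overcome by stretching annuli in the time direction. We measure the tails in $L^1$ instead. If $z$ vanishes outside a set $\Omega$ of finite measure, then
\[
\|\Dh z\|_{L^1(M\setminus\Omega)}\le\|\Dh z\|_{L^1(\Omega)} .
\]
As a result, one metric and one extrapolation step suffice. If the right-hand side is compared with the tail outside an enlargement of $\Omega$ along the flow, one even gains a small factor. This gain leads to the endpoint $p=1$.

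\subsection{Main results and strategy}

The energy space is
\[
\EE:=\{u\in\dom(\Dh):X_1u,\dots,X_mu\in L^2\}.
\]
The operator $\cH$ is defined by a sesquilinear form on $\EE$ in Section~\ref{sec:op}. For parabolic and kinetic operators this is the realization used in \cite{BEK,N26}. We write $\cE_\lambda:=(1+\lambda^2\cH)^{-1}$ and
\[
p_-(\cH):=\inf\{p\ge1:(\cE_\lambda)_{\lambda>0}\text{ is uniformly bounded on }L^p\}.
\]
We also fix an exponent $d>2$ for which the doubling property \eqref{eq:doubling} holds. For parabolic operators on $\R^{n+1}$ one can take $d=n+2$.

\begin{thm}\label{thm:main}
Assume \textup{(G)} or \textup{(C)}, and let $A$ satisfy \eqref{eq:ell}.
\begin{enumerate}[(1)]
\item \textbf{Square root estimate:} The operator $\cH$ is $m$-accretive on $L^2$, $\dom(\cH^{1/2})=\EE$, and
\[
\|\cH^{1/2}u\|_2\simeq\sum_{j=1}^m\|X_ju\|_2+\|\Dh u\|_2\qquad(u\in\EE).
\]
The constants depend on $A$ only through $a_0$ and $a_1$.
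\item \textbf{Critical exponent:} We have $p_-(\cH)\le\frac{2d}{d+2}$.
\item \textbf{Sufficient condition:} $\RH$ is bounded on $L^p$ for all $p\in(p_-(\cH),2]$.
\item \textbf{Necessary condition:} If $\RH$ is bounded on $L^p$ for some $p\in(1,2)$, then $p\ge p_-(\cH)$.
\item \textbf{Real coefficients:} If $A$ is real, then $p_-(\cH)=1$ and the full transform $\RH$ is of weak type $(1,1)$. With an absolute constant $C$ and $K:=\|\RH\|_{L^2\to L^2}$,
\[
\|\RH\|_{L^1\to L^{1,\infty}}\le CK,\qquad\|\RH\|_{L^p\to L^p}\le\frac{CK}{p-1}\quad(1<p\le2).
\]
\end{enumerate}
\end{thm}

Here $\RH$ is the bounded operator on $L^2$ that maps $\cH^{1/2}u$ to $\D u$ and vanishes on $\ker\cH$. This kernel is trivial in (G) and consists of the constants in (C).

For parabolic operators, parts (2)--(4) are due to \cite{BEK}, where the inequality in (2) is moreover shown to be strict, and sharp for $n\ge2$. We do not extend these two refinements. To our knowledge, the $L^p$ statements are new for kinetic operators, and the weak type bound for the non-local component is new even in the parabolic case.

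Part (5) follows from a theorem that involves no geometry. Its first-order component $\nabla$ is an abstract local operator.

\begin{thm}\label{thm:free}
Let $(M,\mu)$ be any $\sigma$-finite measure space, and let $X_0$ generate a strongly continuous group on $L^2$ induced by a measurable measure-preserving flow. Let $G$ be $m$-accretive on $L^2$, with $\|(1+\delta G)^{-1}f\|_1\le\|f\|_1$ for $\delta>0$ and $f\in L^1\cap L^2$. Let $\nabla:\dom(G)\to L^2(M;\C^m)$ be a linear map such that $\nabla z=0$ a.e.\ on $\{z=0\}$. Suppose that $\dom(G)\subseteq\dom(\Dh)$ and that $\D=(\nabla,\Dh)$ satisfies
\[
\|\D u\|_2\le K\|Gu\|_2\qquad(u\in\dom(G)).
\]
Then $\D G^{-1}$, extended by zero on $\ker G$, is of weak type $(1,1)$ with bound $CK$, where $C$ is an absolute constant.
\end{thm}

The paper is organized as follows.

\textbf{Geometry and coercivity:} Section~\ref{sec:geo} collects the geometric tools. Section~\ref{sec:op} constructs $\cH$ and estimates its resolvents.

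\textbf{The square root estimate:} Part (1) is proved in Section~\ref{sec:kato} by a principal part approximation and a $T(b)$ argument.

\textbf{Riesz transform bounds:} Part (2) is proved in Section~\ref{sec:crit}, and parts (3) and (4) in Section~\ref{sec:riesz}.

\textbf{The endpoint:} Section~\ref{sec:real} contains the proofs of Theorem~\ref{thm:free} and of part (5). Some remaining questions are listed in Section~\ref{sec:open}.

\subsection{Notation}

\begin{enumerate}[label=$\blacklozenge$]
\item The degree of $X_j$ is $[j]$, where $[0]=2$ and $[j]=1$ for $j\ge1$. We write $\nabla=(X_1,\dots,X_m)$, so that $\cH=X_0+\nabla^*A\nabla$.
\item We write $|F|=\mu(F)$ and $g_F=\fint_Fg$. If $B$ is a ball, then $\kappa B$ is the concentric ball with $\kappa$ times the radius.
\item Implicit constants may depend on $M$, $\mu$, the vector fields, $a_0$, $a_1$, the exponents, and the constants in any assumed resolvent bounds. The letter $c$ denotes small positive constants of the same kind.
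\item Replacing $(X_0,A)$ by $(-X_0,A^*)$ preserves all hypotheses. Hence every result on $\cH$ also applies to $\cH^*$.
\end{enumerate}

\section{Toolbox for H\"ormander vector fields}\label{sec:geo}

\subsection{The control distance}

Let $\rho(x,y)$ be the infimum of all $r>0$ for which $x$ and $y$ are joined by an absolutely continuous curve $\gamma:[0,1]\to M$ with $\gamma'=\sum_{j=0}^mb_jX_j(\gamma)$ and $|b_j|\le r^{[j]}$. This is a metric that induces the topology of $M$. Its balls $B(x,r)$ are relatively compact, and $\rho(x,e^{tX_j}x)\le|t|^{1/[j]}$. Let $\mathbb B$ be the unit ball of $\R^{\dim M}$.

\begin{thm}[{\cite{NSW}; see \cite[Chapter~3]{Str}}]\label{thm:NSW}
The measure $\mu$ is doubling for $\rho$. There is $r_0>0$ such that for all $x\in M$ and $r<r_0$ there is a diffeomorphism $\Phi$ from $\mathbb B$ onto an open subset of $B(x,r)$, with $\Phi(0)=x$, that has the following properties uniformly in $x$ and $r$.
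\begin{enumerate}[(i)]
\item The density of $\Phi^*\mu$ is comparable to $|B(x,r)|$.
\item The fields $Y_j:=\Phi^*(r^{[j]}X_j)$ are bounded in $C^k(\mathbb B)$ for every $k$. At each point, some determinant formed from their brackets of bounded length is bounded away from zero.
\end{enumerate}
\end{thm}

In (G) this follows by translation and dilation, with $r_0=\infty$. By (ii), for each $\eps>0$ the set $\Phi(\eps\mathbb B)$ contains a ball $B(x,c_\eps r)$. We fix $d>2$ with
\begin{equation}\label{eq:doubling}
|B(x,\kappa r)|\lesssim\kappa^d|B(x,r)|\qquad(\kappa\ge1).
\end{equation}
Since $M$ is connected, we also have reverse doubling: $|B(x,s)|\gtrsim(s/r)^c|B(x,r)|$ for $r\le s\le\diam M$.

\begin{lem}\label{lem:cutoff}
Let $r>0$.
\begin{enumerate}[(i)]
\item For every real $1$-Lipschitz function $g$ there is a smooth real function $g_r$ with $|g_r-g|\lesssim r$ and $|X_jg_r|\lesssim r^{1-[j]}$.
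\item For every $F\subseteq M$ there is a smooth $\chi:M\to[0,1]$ that equals $1$ on $F$, is supported in $\{\rho(\cdot,F)<r\}$, and satisfies $|X_j\chi|\lesssim r^{-[j]}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), a constant function works if $r\ge r_0$. Otherwise take a maximal $cr$-separated set $(x_k)$ and transport a fixed bump function by the maps $\Phi$ belonging to $(x_k,r)$. After normalization this gives a partition of unity $(\phi_k)$ with bounded overlap, $\operatorname{supp}\phi_k\subseteq B(x_k,r)$ and $|X_j\phi_k|\lesssim r^{-[j]}$. Put $g_r=\sum g(x_k)\phi_k$ and note that $X_jg_r=\sum(g(x_k)-g)X_j\phi_k$. For (ii), apply (i) to $g=\rho(\cdot,F)$ at scale $cr$ and compose $g_{cr}/r$ with a smooth step function.
\end{proof}

We use Christ's dyadic cubes \cite{Chr}. For some $\vartheta\in(0,1)$ there are nested partitions of $M$, up to null sets, into cubes $Q$ of size $\ell(Q)=\vartheta^k$, $k\in\mathbb Z$. Each $Q$ contains a ball of radius $c\,\ell(Q)$ and lies in a concentric ball $B_Q$ of radius comparable to $\ell(Q)$. For some $\eta>0$,
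\begin{equation}\label{eq:thin}
|\{x\in Q:\rho(x,M\setminus Q)\le t\,\ell(Q)\}|\lesssim t^\eta|Q|\qquad(t>0).
\end{equation}
Cubes of different generations are regarded as distinct. For $\vartheta^{k+1}<\lambda\le\vartheta^k$ we write $\square_\lambda$ for the $k$th generation and $S_\lambda$ for averaging over its cubes.

\subsection{The half-order derivative}

This subsection is valid in the generality of Theorem~\ref{thm:free}. Let $\theta_h$ be the flow of $X_0$. The generator of the unitary group $u\mapsto u\circ\theta_h$ is skew-adjoint, and we write it as $X_0=J|X_0|$ with $J^*=-J$. For $u\in\dom(\Dh)$ the spectral theorem gives
\begin{gather}
\Dh u=\lim_{\eps\to0}c_0\int_{|h|>\eps}\frac{u-u\circ\theta_h}{|h|^{3/2}}\dd h\quad\text{in }L^2,\qquad c_0=\frac1{2\sqrt{2\pi}},\label{eq:rep}\\
2\pi\|\Dh u\|_2^2=\int_\R\frac{\|u\circ\theta_h-u\|_2^2}{h^2}\dd h.\label{eq:diff}
\end{gather}
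Finiteness of the last integral characterizes $\dom(\Dh)$. Likewise, $u\circ\theta_h-u$ is the integral of $(\Dh u)\circ\theta_s$ against the kernel $(2\pi)^{-1/2}(|s-h|^{-1/2}-|s|^{-1/2})$. Hence
\begin{equation}\label{eq:modulus}
\|u\circ\theta_h-u\|_p\lesssim|h|^{1/2}\|\Dh u\|_p\qquad(1\le p\le2).
\end{equation}
For a measurable set $F$ we put
\[
\omega_F(x):=c_0\int_\R\one_F(\theta_hx)\,|h|^{-3/2}\dd h .
\]
The next lemma is a form of Kato's inequality. A similar estimate for symmetric semigroups is used in \cite[Section~5]{BSD}.

\begin{lem}\label{lem:tail}
Let $z\in\dom(\Dh)$ vanish outside a set $\Omega$ of finite measure, and let $F\subseteq M\setminus\Omega$. Then
\[
\|\Dh z\|_{L^1(F)}\le\int_\Omega|z|\,\omega_F\qquad\text{and}\qquad\int_\Omega|z|\,\omega_{M\setminus\Omega}\le\|\Dh z\|_{L^1(\Omega)} .
\]
In particular, $\|\Dh z\|_1\le2|\Omega|^{1/2}\|\Dh z\|_2$.
\end{lem}

\begin{proof}
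Let $D_\eps z$ be the truncated integral in \eqref{eq:rep}. On $F$ we have $|D_\eps z|\le c_0\int|z\circ\theta_h||h|^{-3/2}\dd h$. Integration over $F$, invariance of $\mu$ and Fatou's lemma give the first inequality. For the second,
\begin{align*}
\int_\Omega|D_\eps z|\ge\Re\int_\Omega D_\eps z\;\overline{\sgn z}
&\ge c_0\int_{|h|>\eps}\Bigl(\|z\|_1-\int_\Omega|z\circ\theta_h|\Bigr)\frac{\mathrm dh}{|h|^{3/2}}\\
&=c_0\int_{|h|>\eps}\int_{M\setminus\Omega}|z\circ\theta_h|\,\frac{\mathrm dh}{|h|^{3/2}},
\end{align*}
and we let $\eps\to0$.
\end{proof}

\subsection{Poincar\'e inequalities}

The following variant of Jerison's inequality \cite{Jer} is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:poincare}
There is $\kappa\ge1$ such that the following hold for all balls $B$ of radius $r$.
\begin{enumerate}[(i)]
\item If $g,X_0g,\dots,X_mg\in L^2$, then
\[
\int_B|g-g_B|^2\lesssim\int_{\kappa B}r^2|\nabla g|^2+r^4|X_0g|^2 .
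\]
\item If $u\in\EE$, $1\le p\le2$ and $0\le\frac1p-\frac1q<\frac1d$, then
\[
\|u-u_B\|_{L^q(B)}\lesssim\min(r,\diam M)\,|B|^{\frac1q-\frac1p}\,\|\D u\|_p .
\]
\end{enumerate}
\end{lem}

\section{The operator $\cH$: definition and resolvent estimates}\label{sec:op}

\subsection{Constant coefficients}

Let $W^k(O)$ be the space of functions on an open set $O$ with $X_{j_1}\cdots X_{j_l}u\in L^2(O)$ whenever $[j_1]+\dots+[j_l]\le k$. We rely on the following classical result.

\begin{thm}[{\cite{Hor}, \cite[\S18]{RS}; see also \cite{BB,Str}}]\label{thm:RS}
The operators $\mathcal L=\pm X_0+\nabla^*\nabla$ are hypoelliptic. Let $k\ge0$ be even and let $O\Subset O'\Subset M$ be open. If $u\in L^2(O')$ and $\mathcal Lu\in W^k(O')$, then $u\in W^{k+2}(O)$ and
\[
\|u\|_{W^{k+2}(O)}\lesssim\|\mathcal Lu\|_{W^k(O')}+\|u\|_{L^2(O')} .
\]
\end{thm}

Let $\cH_0$ be the closure of the accretive operator $X_0+\nabla^*\nabla$ on $C_c^\infty(M)$. If $v\in L^2$ solves $(1\pm X_0+\nabla^*\nabla)v=0$, then $v$ is smooth. Testing with $\chi^2v$, where $\chi$ is a cutoff for $B(x,R)$ at scale $R$, gives $\|\chi v\|_2\lesssim R^{-1}\|v\|_2$, and so $v=0$. Therefore $\cH_0$ is $m$-accretive, and $\cH_0^*$ is the closure of $-X_0+\nabla^*\nabla$. We set
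\[
\Lambda:=(\cH_0^*\cH_0)^{1/4},\qquad\Lambda_*:=(\cH_0\cH_0^*)^{1/4}.
\]
The polar decomposition reads $\cH_0=U\Lambda^2$. Here $U$ is a partial isometry with initial space $\overline{\ran}\,\Lambda$, and we have $\cH_0^*=\Lambda^2U^*$ and $\Lambda_*=U\Lambda U^*$.

\begin{lem}\label{lem:maximal}
We have $\dom(\cH_0)=\dom(\cH_0^*)$ and $\|\cH_0u\|_2\simeq\|\cH_0^*u\|_2$. Moreover,
\[
\|X_0u\|_2+\|\nabla^2u\|_2\lesssim\|\Lambda^2u\|_2,\qquad\|X_0\nabla u\|_2^2\lesssim\|\Lambda^6u\|_2\|u\|_2
\]
for $u\in\dom(\Lambda^2)$ and $u\in\dom(\Lambda^6)$, respectively.
\end{lem}

\begin{proof}
Theorem~\ref{thm:RS} holds with $O=O'=M$. In (C) this is a special case, and in (G) it follows by summing over left translates of a ball. Apply it to $u\in\dom(\Lambda^2)$, or successively to $\cH_0^*\cH_0u$, $\cH_0u$ and $u$ if $u\in\dom(\Lambda^6)$. We get
\[
\|Pu\|_2\lesssim\|\Lambda^ku\|_2+\|u\|_2
\]
for $P=X_0$ or $P=X_iX_j$ with $k=2$, and for $P=X_i^*X_0^2X_i$ with $k=6$. Here $i,j\ge1$.

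The term $\|u\|_2$ can be dropped. In (G) this follows by dilation. In (C), Lemma~\ref{lem:poincare}(i) shows that the finite rank operators $S_\lambda$ approximate the embedding $W^2(M)\subseteq L^2$ in norm. Thus $\Lambda$ has discrete spectrum. If $\cH_0u=0$, then $\nabla u=0$, hence $X_0u=0$, and $u$ is constant. So $\|u-u_M\|_2\lesssim\|\Lambda^ku\|_2$, and it remains to note that $P1=0$.

The last estimate of the lemma follows from $\|X_0X_iu\|_2^2=-\langle X_i^*X_0^2X_iu,u\rangle$. The first assertion follows from $\cH_0^*=\cH_0-2X_0$ on $C_c^\infty$ and symmetry.
\end{proof}

For $\lambda\in(0,\infty]$ we write
\[
\|u\|_{(\lambda)}:=\|\D u\|_2+\lambda^{-1}\|u\|_2 .
\]

\begin{lem}\label{lem:energy}
We have $\EE=\dom(\Lambda)$ and $\|\D u\|_2\simeq\|\Lambda u\|_2$. In particular, $C_c^\infty$ is dense in $\EE$. If $\lambda\in(0,\infty]$ and $u\in L^2$ satisfies
\begin{equation}\label{eq:transfer}
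|\langle u,\cH_0^*\phi\rangle|\le C_u\|\phi\|_{(\lambda)}\qquad(\phi\in C_c^\infty),
\end{equation}
then $u\in\EE$ and $\|\D u\|_2\lesssim C_u+\lambda^{-1}\|u\|_2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:maximal} and the Heinz inequality, $\|\Lambda_*u\|_2\simeq\|\Lambda u\|_2$ and $\|\Dh u\|_2\lesssim\|\Lambda u\|_2$ on $\dom(\Lambda)=\dom(\Lambda_*)$. For $u\in C_c^\infty$, which is a core for $\Lambda^2$ and hence for $\Lambda$,
\[
\|\nabla u\|_2^2=\Re\langle\cH_0u,u\rangle=\Re\langle\Lambda u,\Lambda U^*u\rangle\le\|\Lambda u\|_2\|\Lambda_*u\|_2 .
\]
Thus $\dom(\Lambda)\subseteq\EE$ and $\|\D u\|_2\lesssim\|\Lambda u\|_2$.

Now assume \eqref{eq:transfer}, which extends to all $\phi\in\dom(\cH_0^*)$. Let $\psi=\one_{[a,b]}(\Lambda)u$, where $a>0$ and $\lambda^{-1}\le a<b<\infty$, and put $\phi=U\psi$. Then $\cH_0^*\phi=\Lambda^2\psi$ and
\[
\|\phi\|_{(\lambda)}\lesssim\|\Lambda_*\phi\|_2+\lambda^{-1}\|\psi\|_2\le2\|\Lambda\psi\|_2 .
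\]
Hence $\|\Lambda\psi\|_2^2=\langle u,\Lambda^2\psi\rangle\lesssim C_u\|\Lambda\psi\|_2$. The spectral interval $[0,\lambda^{-1}]$ contributes at most $\lambda^{-1}\|u\|_2$ to $\|\Lambda u\|_2$. So $u\in\dom(\Lambda)$ and $\|\Lambda u\|_2\lesssim C_u+\lambda^{-1}\|u\|_2$.

Finally, for $u\in\EE$ we have $\langle u,\cH_0^*\phi\rangle=\langle J\Dh u,\Dh\phi\rangle+\langle\nabla u,\nabla\phi\rangle$. This is \eqref{eq:transfer} with $\lambda=\infty$ and $C_u=\|\D u\|_2$.
\end{proof}

\subsection{Rough coefficients}

We define $\cH$ from $\EE$ to its anti-dual $\EE^*$ by
\[
\langle\cH u,v\rangle:=\langle J\Dh u,\Dh v\rangle+\langle A\nabla u,\nabla v\rangle ,
\]
and we abbreviate the first term by $\langle X_0u,v\rangle$. Let $\zeta$ be real and smooth, with $\zeta$ and all $X_j\zeta$ bounded. By \eqref{eq:diff}, multiplication by $\zeta$ is bounded on $\EE$. By density of $C_c^\infty$, the Leibniz rule holds for $X_0(\zeta u)$ in $\EE^*$, and
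\begin{equation}\label{eq:skew}
\Re\langle X_0u,\zeta u\rangle=-\frac12\int(X_0\zeta)|u|^2\qquad(u\in\EE).
\end{equation}

\begin{prop}[Hidden coercivity]\label{prop:coercive}
Let $\lambda\in(0,\infty]$ and $u\in\EE$. If
\[
|\langle(\lambda^{-2}+\cH)u,\phi\rangle|\le C_u\|\phi\|_{(\lambda)}\qquad(\phi\in\EE),
\]
then $\|u\|_{(\lambda)}\lesssim C_u$.
\end{prop}

\begin{proof}
Taking $\phi=u$ gives $\lambda^{-2}\|u\|_2^2+a_0\|\nabla u\|_2^2\le C_u\|u\|_{(\lambda)}$. On the other hand,
\[
\langle u,\cH_0^*\phi\rangle=\langle(\lambda^{-2}+\cH)u,\phi\rangle-\lambda^{-2}\langle u,\phi\rangle+\langle(1-A)\nabla u,\nabla\phi\rangle .
\]
Lemma~\ref{lem:energy} therefore yields
\[
\|u\|_{(\lambda)}\lesssim C_u+\lambda^{-1}\|u\|_2+\|\nabla u\|_2\lesssim C_u+(C_u\|u\|_{(\lambda)})^{1/2}.\qedhere
\]
\end{proof}

The same estimate holds for the adjoint form. Hence $1+\lambda^2\cH:\EE\to\EE^*$ is an isomorphism for $0<\lambda<\infty$, and we denote its inverse by $\cE_\lambda$. The part of $\cH$ in $L^2$, again called $\cH$, is $m$-accretive, and its adjoint belongs to the adjoint form. Moreover,
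\begin{equation}\label{eq:resolvent}
\|\cE_\lambda f\|_2\le\|f\|_2,\qquad\lambda\|\D\cE_\lambda f\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{Off-diagonal estimates}

\begin{lem}\label{lem:weighted}
There is $c>0$ such that for all $\lambda>0$, all real $1$-Lipschitz functions $g$, and all $f\in L^2$ and $\f\in(L^2)^m$,
\[
\|e^{cg/\lambda}\,\cE_\lambda(f+\lambda\nabla^*\f)\|_2\lesssim\|e^{cg/\lambda}f\|_2+\|e^{cg/\lambda}\f\|_2 .
\]
\end{lem}

\begin{proof}
By truncation we may assume that $g$ is bounded. Put $\zeta=e^{cg_\lambda/\lambda}$ with $g_\lambda$ from Lemma~\ref{lem:cutoff}. Then $\zeta\simeq e^{cg/\lambda}$ and $|X_j\zeta|\le Cc\lambda^{-[j]}\zeta$, with $C$ independent of $c$. Test the equation for $u=\cE_\lambda(f+\lambda\nabla^*\f)$ with $\zeta^2u$ and use \eqref{eq:skew}. For $Z:=\|\zeta u\|_2+\lambda\|\zeta\nabla u\|_2$ this gives
\[
Z^2\lesssim cZ^2+(\|\zeta f\|_2+\|\zeta\f\|_2)Z .
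\]
It suffices to take $c$ small.
\end{proof}

In particular, for $\sigma\ge\lambda$ and $x\in M$ the operators $\cE_\lambda$ and $\lambda\cE_\lambda\nabla^*$ are uniformly bounded for the norms $\|e^{\pm c\rho(\cdot,x)/\sigma}\cdot\|_2$. By density they extend to the spaces with decaying weight, which contain the constants. We have
\begin{equation}\label{eq:conservation}
\cE_\lambda1=1 .
\end{equation}
Indeed, let $\chi_R$ be a cutoff for $B(x,R)$ at scale $R$. Then $\chi_R-\cE_\lambda\chi_R=\lambda^2\cE_\lambda(X_0\chi_R+\nabla^*A\nabla\chi_R)$ tends to zero in the weighted space as $R\to\infty$.

\begin{lem}[Caccioppoli inequality]\label{lem:cacc}
Let $\zeta$ be real and smooth with $|\zeta|\le1$ and $|X_j\zeta|\lesssim r^{-[j]}$, and let $F$ be the $r$-neighbourhood of its support. Then for $v\in\dom(\cH)$,
\[
r\|\D(\zeta v)\|_2\lesssim\|v\|_{L^2(F)}+r^2\|\cH v\|_{L^2(F)} .
\]
\end{lem}

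\begin{proof}
Let $\chi$ be a cutoff for $\operatorname{supp}\zeta$ at scale $r$. Testing $\cH v$ with $\chi^2v$ bounds $r\|\chi\nabla v\|_2$ by the right-hand side. Now apply Proposition~\ref{prop:coercive} with $\lambda=r$ to the identity
\[
(r^{-2}+\cH)(\zeta v)=\zeta(r^{-2}v+\cH v)+(X_0\zeta)v-A\nabla v\cdot\nabla\zeta+\nabla^*(vA\nabla\zeta).\qedhere
\]
\end{proof}

\section{The square root estimate}\label{sec:kato}

Put $\ell_\infty=\infty$ in (G) and $\ell_\infty=1$ in (C). We define
\[
\Theta_\lambda\f:=\lambda\cE_\lambda\nabla^*(A\f).
\]
Its principal part $\gamma_\lambda:M\to\C^m$ is given by $\gamma_\lambda\cdot\xi:=\Theta_\lambda\xi$ for constant vectors $\xi\in\C^m$.

\subsection{Principal part approximation}

\begin{lem}\label{lem:pp}
The following estimates hold whenever their right-hand sides are finite.
\begin{enumerate}[(i)]
\item $\|\gamma_\lambda\cdot S_\lambda\f\|_2\lesssim\|S_\lambda\f\|_2$.
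\item $\|\Theta_\lambda\f-\gamma_\lambda\cdot S_\lambda\f\|_2\lesssim\lambda\|\nabla\f\|_2+\lambda^2\|X_0\f\|_2$ for $\f\in(L^2)^m$.
\item If $u\in\EE$, $\ell(Q)\le\ell_\infty$ and $0<t\le1$, then
\[
\Bigl|\fint_Q\nabla u\Bigr|^2\lesssim t^\eta\fint_Q|\nabla u|^2+\frac1{(t\,\ell(Q))^2}\fint_Q|u|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $Q\in\square_\lambda$, Lemma~\ref{lem:weighted} gives
\[
\int_Q|\Theta_\lambda\f|^2\lesssim\sum_{j\ge0}e^{-c2^j}\int_{2^jB_Q}|\f|^2 .
\]
Hence $\fint_Q|\gamma_\lambda|^2\lesssim1$, which implies (i). On $Q$, the function in (ii) equals $\Theta_\lambda(\f-\f_Q)$. By doubling and Lemma~\ref{lem:poincare}(i),
\[
\int_{2^jB_Q}|\f-\f_Q|^2\lesssim2^{j(d+4)}\int_{\kappa2^jB_Q}\lambda^2|\nabla\f|^2+\lambda^4|X_0\f|^2 .
\]
As $Q$ runs through $\square_\lambda$, the balls $\kappa2^jB_Q$ overlap at most $C2^{jd}$ times. Summation yields (ii).

For (iii), let $\chi$ be a cutoff at scale $t\ell(Q)$ for the set of points in $Q$ at distance more than $t\ell(Q)$ from $M\setminus Q$. Then
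\[
\int_QX_iu=\int_Q(1-\chi)X_iu+\int_Qu\,X_i^*\chi .
\]
The first term is controlled by \eqref{eq:thin}. For the second, $X_i^*\chi=-X_i\chi-\chi\Div X_i$. The divergence vanishes in (G) and is bounded in (C), so $|X_i^*\chi|\lesssim(t\ell(Q))^{-1}$.
\end{proof}

\begin{prop}\label{prop:pp}
For $u\in\EE$,
\[
\int_0^{\ell_\infty}\|\lambda\cE_\lambda\cH u-\gamma_\lambda\cdot S_\lambda\nabla u\|_2^2\,\frac{\mathrm d\lambda}\lambda\lesssim\|\D u\|_2^2 .
\]
\end{prop}

\begin{proof}
Let $T_\lambda u$ be the function inside the norm. The operator $T_\lambda$ is bounded from $\EE$ to $L^2$ and vanishes on $\ker\Lambda$. Put $u_k=\one_{(2^k,2^{k+1}]}(\Lambda)u$ for $k\in\mathbb Z$.

Suppose first that $2^k\lambda\le1$. We write $\lambda\cE_\lambda\cH u_k=\lambda\cE_\lambda X_0u_k+\Theta_\lambda\nabla u_k$. Lemmas~\ref{lem:pp}(ii) and~\ref{lem:maximal} give
\[
\|T_\lambda u_k\|_2\lesssim\lambda\|X_0u_k\|_2+\lambda\|\nabla^2u_k\|_2+\lambda^2\|X_0\nabla u_k\|_2\lesssim2^k\lambda\,\|\Lambda u_k\|_2 .
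\]
Suppose now that $2^k\lambda>1$. We use $\lambda\cE_\lambda\cH=\lambda^{-1}(1-\cE_\lambda)$ and parts (i) and (iii) of Lemma~\ref{lem:pp} with $t=(2^k\lambda)^{-1/2}$. This gives
\[
\|T_\lambda u_k\|_2\lesssim\lambda^{-1}\|u_k\|_2+\|S_\lambda\nabla u_k\|_2\lesssim(t^{\eta/2}+t)\|\Lambda u_k\|_2 .
\]
In both cases $\|T_\lambda u_k\|_2\lesssim\min(2^k\lambda,(2^k\lambda)^{-1})^c\|\Lambda u_k\|_2$. Since $\sum_k\|\Lambda u_k\|_2^2\simeq\|\D u\|_2^2$, Schur's test completes the proof.
\end{proof}

\subsection{The Carleson estimate}

The stopping time argument below is that of \cite{AHLMT}.

\begin{prop}\label{prop:carleson}
For every dyadic cube $Q$ with $\ell(Q)\le\ell_\infty$,
\[
\int_0^{\ell(Q)}\int_Q|\gamma_\lambda|^2\dd\mu\,\frac{\mathrm d\lambda}\lambda\lesssim|Q| .
\]
\end{prop}

\begin{proof}
Write $\ell=\ell(Q)$ and $\widehat Q=Q\times(0,\ell]$, and fix a unit vector $\xi\in\C^m$.

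\emph{Step 1: A test field.}
Let $\chi$ be a cutoff for $Q$ at scale $\ell$. With $\tau=\eps\ell$ and $\eps\in(0,1)$ to be chosen, put
\[
w:=-(\tau^{-2}+\cH)^{-1}\nabla^*(A\chi\xi),\qquad\f:=\chi\xi+\nabla w .
\]
By Proposition~\ref{prop:coercive}, $\|\D w\|_2+\tau^{-1}\|w\|_2\lesssim|Q|^{1/2}$. Thus $\|\f\|_2^2\le C_0|Q|$ for some $C_0\ge1$. Lemma~\ref{lem:pp}(iii) with $t=\eps^{1/2}$ gives $|\f_Q-\xi|\lesssim\eps^{\eta/4}+\eps^{1/2}$. We fix $\eps$, independently of $Q$ and $\xi$, so that
\[
\Re(\f_Q\cdot\bar\xi)\ge\tfrac34 .
\]
The equation for $w$ implies $\lambda\cE_\lambda\cH w+\Theta_\lambda(\chi\xi)=-\lambda\tau^{-2}\cE_\lambda w$. Hence
\begin{align*}
\gamma_\lambda\cdot S_\lambda\f
&=\bigl(\gamma_\lambda\cdot S_\lambda\nabla w-\lambda\cE_\lambda\cH w\bigr)\\
&\quad+\bigl(\gamma_\lambda\cdot S_\lambda(\chi\xi)-\Theta_\lambda(\chi\xi)\bigr)-\lambda\tau^{-2}\cE_\lambda w .
\end{align*}
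The first term is handled by Proposition~\ref{prop:pp}. For $\lambda\le\ell$ the other two have $L^2$ norm at most $C(\lambda/\ell)|Q|^{1/2}$, by Lemma~\ref{lem:pp}(ii) and the bound for $w$. Therefore
\begin{equation}\label{eq:testfield}
\int_0^\ell\|\gamma_\lambda\cdot S_\lambda\f\|_2^2\,\frac{\mathrm d\lambda}\lambda\lesssim|Q| .
\end{equation}

\emph{Step 2: Stopping time.}
Put $C_1=8C_0$. Select the maximal dyadic cubes $Q'\subseteq Q$ for which $|\f_{Q'}|>C_1$ or $\Re(\f_{Q'}\cdot\bar\xi)<\frac12$. The cube $Q$ itself is not selected. Let $Z_1$ be the union of the selected cubes with the first property, $Z_2$ the union of the other selected cubes, and $Z_0$ the rest of $Q$. Then $|Z_1|\le C_0C_1^{-2}|Q|$, and so
\begin{align*}
\tfrac34|Q|\le\Re\int_Q\f\cdot\bar\xi
&\le\tfrac12|Z_2|+(C_0|Q|)^{1/2}\bigl(|Z_1|^{1/2}+|Z_0|^{1/2}\bigr)\\
&\le\tfrac58|Q|+(C_0|Q||Z_0|)^{1/2}.
\end{align*}
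Consequently, $\sum|Q'|\le(1-\frac1{64C_0})|Q|$.

\emph{Step 3: Iteration.}
Let $\nu_\xi$ be the restriction of the measure $|\gamma_\lambda|^2\dd\mu\dd\lambda/\lambda$ to the set where $\bigl|\gamma_\lambda-|\gamma_\lambda|\bar\xi\bigr|\le|\gamma_\lambda|/(4C_1)$. On $\widehat Q\setminus\bigcup\widehat{Q'}$ we have $|S_\lambda\f|\le C_1$ and $\Re(S_\lambda\f\cdot\bar\xi)\ge\frac12$. Hence $|\gamma_\lambda\cdot S_\lambda\f|\ge|\gamma_\lambda|/4$ holds there $\nu_\xi$-almost everywhere, and \eqref{eq:testfield} gives
\[
\nu_\xi\Bigl(\widehat Q\setminus\bigcup\widehat{Q'}\Bigr)\lesssim|Q| .
\]
Repeat the construction in each $Q'$ with the same $\xi$, and continue in this way. Every point of $\widehat Q$ lies in only finitely many selected boxes, so a geometric series gives $\nu_\xi(\widehat Q)\lesssim|Q|$. Finally, let $\xi$ run through a finite $(4C_1)^{-1}$-net in the unit sphere of $\C^m$.
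\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
Let $u\in\EE$. Propositions~\ref{prop:pp} and~\ref{prop:carleson}, together with the dyadic Carleson embedding theorem, show that
\begin{equation}\label{eq:quadratic}
\int_0^\infty\|\lambda\cH\cE_\lambda u\|_2^2\,\frac{\mathrm d\lambda}\lambda\lesssim\|\D u\|_2^2 .
\end{equation}
In (C), the range $\lambda\ge1$ is covered by $\|\lambda\cH\cE_\lambda u\|_2\le2\lambda^{-1}\|u-u_M\|_2$ and Lemma~\ref{lem:poincare}(ii).

Since $\cH$ is $m$-accretive, the left-hand side of \eqref{eq:quadratic} is comparable to $\|\cH^{1/2}u\|_2^2$ for $u\in\dom(\cH^{1/2})$; see \cite[Chapter~7]{Haa}. Apply this to $\cE_su$, use that $\cE_s$ is a contraction commuting with $\cH\cE_\lambda$, and let $s\to0$. We obtain $\EE\subseteq\dom(\cH^{1/2})$ and $\|\cH^{1/2}u\|_2\lesssim\|\D u\|_2$. The same holds for $\cH^*$. For $u\in\dom(\cH)$ and $\phi\in\EE$ it follows that
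\[
|\langle\cH u,\phi\rangle|=|\langle\cH^{1/2}u,(\cH^*)^{1/2}\phi\rangle|\lesssim\|\cH^{1/2}u\|_2\|\D\phi\|_2 .
\]
Proposition~\ref{prop:coercive} with $\lambda=\infty$ gives $\|\D u\|_2\lesssim\|\cH^{1/2}u\|_2$. As $\dom(\cH)$ is a core for $\cH^{1/2}$, the proof is complete.
\end{proof}

\section{The critical number}\label{sec:crit}

\begin{defn}
Let $1\le p\le q\le\infty$. A family $(T_\lambda)_{\lambda>0}$ of operators on $L^2$ belongs to $\cO(p,q)$ if for some $c>0$,
\[
\|\one_{B'}T_\lambda(\one_Bf)\|_q\lesssim|B|^{\frac1q-\frac1p}e^{-c\rho(B,B')/\lambda}\|f\|_p
\]
for all $\lambda>0$, all balls $B,B'$ of radius $\lambda$, and all $f\in L^p\cap L^2$.
\end{defn}

By doubling, $|B|$ may be replaced by $|B'|$. Cover $M$ by balls of radius $\lambda$ with bounded overlap and sum the exponential factors. This shows that the composition of families in $\cO(p,q)$ and $\cO(q,r)$ belongs to $\cO(p,r)$, and that families in $\cO(p,q)$ are uniformly bounded on $L^p$. It also shows that for $(T_\lambda)\in\cO(p,2)$ and $b$ supported in $B=B(x,\lambda)$,
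\begin{equation}\label{eq:molecule}
\|e^{c\rho(\cdot,x)/\lambda}\,T_\lambda b\|_2\lesssim|B|^{\frac12-\frac1p}\|b\|_p .
\end{equation}
These estimates can be interpolated by the Riesz--Thorin theorem, and exponential decay at one endpoint suffices. By Lemma~\ref{lem:weighted}, $(\cE_\lambda)\in\cO(2,2)$.

The next lemma contains Theorem~\ref{thm:main}(2). Its Euclidean counterparts can be found in \cite{AE,BEK}.

\begin{lem}\label{lem:critical}
Let $1\le p\le2$.
\begin{enumerate}[(i)]
\item If $p>\frac{2d}{d+2}$, then $(\cE_\lambda)\in\cO(p,2)$. In particular, $p_-(\cH)\le\frac{2d}{d+2}$.
\item If $p>p_-(\cH)$, then $(\cE_\lambda^\beta)\in\cO(p,2)$ for some integer $\beta\ge1$.
\item If $(\cE_\lambda^\beta)\in\cO(p,2)$ for some integer $\beta\ge1$, then $(\cE_\lambda)$ is uniformly bounded on $L^p$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $0\le\frac12-\frac1q<\frac1d$ and let $B$ have radius $\lambda$. Lemma~\ref{lem:poincare}(ii) and \eqref{eq:resolvent} give $\|\cE_\lambda^*f\|_{L^q(B)}\lesssim|B|^{1/q-1/2}\|f\|_2$. Dualize and interpolate with $\cO(2,2)$.

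(ii) Fix $r\in(p_-(\cH),p)$ and $s\in(\frac{2d}{d+2},2)$. By interpolation, $(\cE_\lambda)\in\cO(r,r)$. A further interpolation with (i) gives $(\cE_\lambda)\in\cO(a,b)$ for
\[
\Bigl(\frac1a,\frac1b\Bigr)=(1-\theta)\Bigl(\frac1r,\frac1r\Bigr)+\theta\Bigl(\frac1s,\frac12\Bigr),\qquad0\le\theta\le1 .
\]
For $b\in[p,2]$, the gain $\frac1a-\frac1b=\theta(\frac1s-\frac12)$ is bounded away from zero. Starting from $b=2$, finitely many compositions yield $(\cE_\lambda^\beta)\in\cO(a,2)$ for some $a\le p$. By H\"older's inequality, $\cO(a,2)\subseteq\cO(p,2)$.

(iii) The powers $\cE_\lambda^\beta$ are uniformly bounded on $L^p$. If $\beta\ge2$, we conclude from the formula
\[
(\sigma+\cH)^{-1}=(\beta-1)\int_\sigma^\infty(t-\sigma)^{\beta-2}(t+\cH)^{-\beta}\dd t .\qedhere
\]
\end{proof}

\section{Boundedness of the Riesz transform}\label{sec:riesz}

We use the following formula from the functional calculus. If $N\ge1$ is an integer and $h\in\ran(\cH)$, then with a normalizing constant $c_N>0$,
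\begin{equation}\label{eq:calderon}
u:=c_N\int_0^\infty\cE_\lambda^{N+1}h\dd\lambda\quad\text{satisfies}\quad u\in\EE,\quad\cH^{1/2}u=h .
\end{equation}
The integral converges absolutely in $L^2$.

\subsection{Sufficient condition}

Theorem~\ref{thm:main}(3) follows from Lemma~\ref{lem:critical}(ii), the next theorem and Marcinkiewicz interpolation.

\begin{thm}\label{thm:sufficient}
Let $1\le p<2$ and suppose that $(\cE_\lambda^\beta)\in\cO(p,2)$ for some integer $\beta\ge1$. Then $\RH$ is of weak type $(p,p)$.
\end{thm}

We fix an integer $N\ge\beta$ with $2N-1>d/2$ and put
\[
P_r:=1-(1-\cE_r^{\beta+1})^N .
\]
This is a linear combination of powers $\cE_r^k$ with $k\ge\beta+1$.

\begin{lem}\label{lem:bad}
Under the assumptions of Theorem~\ref{thm:sufficient}, let $b\in L^2$ be supported in $B=B(x,r)$, with $\|b\|_p\le|B|^{1/p}$. Then
\[
\int_{M\setminus16B}|\RH(1-P_r)b|\lesssim|B| .
\]
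\end{lem}

\begin{proof}
Put $u_\lambda=\cE_\lambda^{N+1}(1-P_r)b$ and $u=c_N\int_0^\infty u_\lambda\dd\lambda$. By \eqref{eq:calderon}, $\RH(1-P_r)b=\D u$.

\emph{Step 1: Size and decay of $u_\lambda$.}
We claim that for $R\ge2r$ and $F_R:=M\setminus B(x,R)$,
\begin{gather}
\|u_\lambda\|_p\lesssim\min(1,r/\lambda)^{2N}\,|B|^{1/p},\label{eq:size}\\
\|u_\lambda\|_{L^2(F_R)}+r^2\|\cH u_\lambda\|_{L^2(F_R)}\lesssim\min(1,r/\lambda)^{2N}e^{-cR/\max(r,\lambda)}|B|^{1/2}.\label{eq:decay}
\end{gather}
Let first $\lambda\ge r$. We have $1-P_r=(r^2\cH)^N\pi(\cE_r)\cE_r^N$ for a polynomial $\pi$. Therefore
\begin{align*}
u_\lambda&=(r/\lambda)^{2N}(1-\cE_\lambda)^N\cE_\lambda\,\pi(\cE_r)\,\cE_r^Nb,\\
r^2\cH u_\lambda&=(r/\lambda)^{2N+2}(1-\cE_\lambda)^{N+1}\pi(\cE_r)\,\cE_r^Nb .
\end{align*}
Estimate \eqref{eq:size} follows from Lemma~\ref{lem:critical}(iii). For \eqref{eq:decay}, apply \eqref{eq:molecule} to $\cE_r^Nb$, and apply Lemma~\ref{lem:weighted} with the weight $e^{c\rho(\cdot,x)/\lambda}$ to the other factors.

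Now let $\lambda\le r$. Again \eqref{eq:size} follows from Lemma~\ref{lem:critical}(iii). We write $u_\lambda=\cE_\lambda^{N+1}b-\cE_\lambda^{N+1}P_rb$. The families $P_r$ and $r^2\cH P_r$ belong to $\cO(p,2)$. So the second term obeys \eqref{eq:decay}, by \eqref{eq:molecule} and Lemma~\ref{lem:weighted} with the weight $e^{c\rho(\cdot,x)/r}$.

For the first term, split $b$ into at most $C(r/\lambda)^d$ pieces supported in balls of radius $\lambda$ centred in $B$. These balls have measure at least $c(\lambda/r)^d|B|$. Applying \eqref{eq:molecule} to $\cE_\lambda^{N+1}$ and $\lambda^2\cH\cE_\lambda^{N+1}$, we obtain the bound
\[
(r/\lambda)^{2d+2}e^{-cR/\lambda}|B|^{1/2}\lesssim e^{-cR/(2r)}|B|^{1/2}.
\]

\emph{Step 2: The distant part of $u$.}
Let $\chi_j$ be a cutoff for $2^jB$ at scale $2^jr$, and put $\zeta_j=\chi_{j+1}-\chi_j$. Then $u=\chi_2u+\sum_{j\ge2}\zeta_ju$ in $\EE$. The $r$-neighbourhood of $\operatorname{supp}\zeta_j$ does not meet $2^{j-1}B$. Lemma~\ref{lem:cacc} and \eqref{eq:decay} give
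\[
\|\D(\zeta_ju)\|_2\lesssim\int_0^\infty\|\D(\zeta_ju_\lambda)\|_2\dd\lambda\lesssim2^{-j(2N-1)}|B|^{1/2}.
\]
Since $\zeta_ju$ is supported in $2^{j+2}B$, Lemma~\ref{lem:tail} turns this into an $L^1$ bound on all of $M$:
\[
\sum_{j\ge2}\|\D(\zeta_ju)\|_1\lesssim\sum_{j\ge2}|2^{j+2}B|^{1/2}\,2^{-j(2N-1)}|B|^{1/2}\lesssim|B| .
\]

\emph{Step 3: The local part of $u$.}
The function $\chi_2u$ is supported in $8B$, so $\nabla(\chi_2u)=0$ outside $16B$. If $y\in8B$ and $\theta_hy\notin16B$, then $|h|\ge64r^2$. Thus $\omega_{M\setminus16B}\lesssim r^{-1}$ on $8B$. By Lemma~\ref{lem:tail} and \eqref{eq:size},
\[
\int_{M\setminus16B}|\Dh(\chi_2u)|\lesssim r^{-1}\|u\|_{L^1(8B)}\lesssim r^{-1}|B|^{1-1/p}\|u\|_p\lesssim|B| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sufficient}]
We treat the good part as in \cite{BK} and the bad part as in \cite{DM}. Let $f\in L^p\cap L^2$ and $\alpha>0$. We may assume $\alpha^p|M|>\|f\|_p^p$, since otherwise there is nothing to prove.

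Let $Q_i$ be the maximal dyadic cubes with $\fint_{Q_i}|f|^p>\alpha^p$, and let $\Omega$ be their union. Write $B_i=B_{Q_i}$, with radius $r_i$, and put $b_i=f\one_{Q_i}$ and $g=f\one_{M\setminus\Omega}$. Then
\[
|g|\le\alpha,\qquad\|b_i\|_p\lesssim\alpha|Q_i|^{1/p},\qquad|\Omega|\le\alpha^{-p}\|f\|_p^p .
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $h\in L^2$, estimate \eqref{eq:molecule} and Kolmogorov's inequality give
\[
\sum_i|\langle P_{r_i}b_i,h\rangle|\lesssim\alpha\sum_i|Q_i|\inf_{Q_i}(\mathcal M|h|^2)^{1/2}\le\alpha\int_\Omega(\mathcal M|h|^2)^{1/2}\lesssim\alpha|\Omega|^{1/2}\|h\|_2 .
\]
The same bound holds for every subfamily. Hence $\tilde g:=g+\sum_iP_{r_i}b_i$ converges in $L^2$, and $\|\tilde g\|_2^2\lesssim\alpha^{2-p}\|f\|_p^p$. Since $f=\tilde g+\sum_i(1-P_{r_i})b_i$, Chebyshev's inequality and Lemma~\ref{lem:bad} yield
\begin{align*}
|\{|\RH f|>2\alpha\}|&\le\frac{\|\RH\tilde g\|_2^2}{\alpha^2}+\sum_i|16B_i|+\frac1\alpha\sum_i\int_{M\setminus16B_i}|\RH(1-P_{r_i})b_i|\\
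&\lesssim\alpha^{-p}\|f\|_p^p .\qedhere
\end{align*}
\end{proof}

\begin{rem}
For a parabolic operator with Gaussian upper bounds, the hypothesis of Theorem~\ref{thm:sufficient} holds with $p=1$ \cite[Section~8]{BEK}. So the full Riesz transform is of weak type $(1,1)$ in that case, even if the coefficients are complex.
\end{rem}

\begin{cor}
If $2\le p<p_-(\cH^*)'$, then $\|\cH^{1/2}u\|_p\lesssim\|\D u\|_p$ for all $u\in\EE$.
\end{cor}

\begin{proof}
The identity $\langle\cH^{1/2}u,(\cH^*)^{1/2}v\rangle=\langle\cH u,v\rangle$ on $\EE\times\EE$ shows that
\[
\cH^{1/2}u=(\mathcal R_{\cH^*})^*(A\nabla u,J\Dh u).
\]
Up to its sign, $J$ is the ergodic Hilbert transform of the flow, which is bounded on $L^p$ \cite{CW}.
\end{proof}

\subsection{Necessary condition}

We follow the strategy of \cite{Aus,BEK}, with a local inequality in place of the global Sobolev embedding.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(4)}]
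Suppose that $\RH$ is bounded on $L^p$ and $1<p<p_-(\cH)$. By interpolation we may increase $p$. So we can assume that $\frac1p-\frac1q<\frac1d$ for some $q\in(p_-(\cH),2)$. Choose $\beta$ with $(\cE_\lambda^\beta)\in\cO(q,2)$. We claim that
\begin{equation}\label{eq:hyper}
\|\cE_\lambda^{\beta+1}f\|_{L^2(B(x,\lambda))}\lesssim|B(x,\lambda)|^{\frac12-\frac1p}\|f\|_p\qquad(f\in L^p\cap L^2).
\end{equation}
Interpolation with $\cO(2,2)$ then gives $(\cE_\lambda^{\beta+1})\in\cO(r,2)$ for all $r\in(p,2)$. By Lemma~\ref{lem:critical}(iii), this contradicts $p<p_-(\cH)$.

It suffices to prove \eqref{eq:hyper} for bounded $f$ with compact support and mean zero. In (G) such functions are dense in $L^p\cap L^2$. In (C) they are dense after subtraction of the mean, and \eqref{eq:hyper} is clear for constants. For such $f$, Lemma~\ref{lem:poincare}(ii) gives
\[
|\langle f,\phi\rangle|\le C_f\|\D\phi\|_2\simeq C_f\|(\cH^*)^{1/2}\phi\|_2\qquad(\phi\in\EE).
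\]
Hence $f=\cH^{1/2}v$ for some $v\in\EE$, and $\|\D v\|_p\lesssim\|f\|_p$. By \eqref{eq:calderon},
\[
\cE_\lambda^{\beta+1}f=c_\beta\int_0^\infty\cH\cE_s^{\beta+1}\cE_\lambda^{\beta+1}v\dd s .
\]
Put $\sigma=\max(s,\lambda)$ and $B_\sigma=B(x,\sigma)$. The integrand equals $\sigma^{-2}Tv$, where
\[
T=\cE_{\min(s,\lambda)}^{\beta+1}(1-\cE_\sigma)\cE_\sigma^\beta .
\]
By Lemma~\ref{lem:weighted}, $T$ satisfies the estimates of $\cO(q,2)$ at scale $\sigma$, uniformly in $s$ and $\lambda$. By \eqref{eq:conservation}, $T1=0$. Thus Lemma~\ref{lem:poincare}(ii) and doubling give
\begin{align*}
\|Tv\|_{L^2(B_\sigma)}&\lesssim|B_\sigma|^{\frac12-\frac1q}\sum_{j\ge0}e^{-c2^j}\|v-v_{B_\sigma}\|_{L^q(2^jB_\sigma)}\\
&\lesssim\min(\sigma,\diam M)\,|B_\sigma|^{\frac12-\frac1p}\|f\|_p .
\end{align*}
Multiply by $\sigma^{-2}$ and integrate in $s$. Since $p<2$, reverse doubling yields \eqref{eq:hyper}.
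\end{proof}

\section{Improvements for real-valued coefficients}\label{sec:real}

In the first two subsections we work under the assumptions of Theorem~\ref{thm:free}, and all constants are absolute.

\subsection{An obstacle decomposition}

Decompositions of the following type go back to Brezis and Strauss \cite{BS}. Their use for weak type bounds is due to \cite{OSS}; see also \cite{CJLL,BSD}. We include a proof, since $G$ is not self-adjoint.

\begin{lem}\label{lem:obstacle}
Let $f\in L^1\cap L^2$ and $\alpha,\eps>0$. Then $f=g+(\eps+G)w$, where $w\in\dom(G)$ and
\[
\|g\|_2^2\le\alpha\|f\|_1,\qquad|\{w\ne0\}|\le\alpha^{-1}\|f\|_1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: A regularized problem.}
For $\delta>0$ put $R_\delta=(1+\delta G)^{-1}$ and $G_\delta=\delta^{-1}(1-R_\delta)=GR_\delta$. The map $\Pi(a):=(|a|-\delta\alpha)_+\sgn a$ is $1$-Lipschitz on $\C$. By the contraction principle there is $w_\delta\in L^2$ with
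\[
(1+\eps\delta)w_\delta=\Pi(a_\delta),\qquad a_\delta:=\delta f+R_\delta w_\delta .
\]
The set $\Omega=\{w_\delta\ne0\}=\{|a_\delta|>\delta\alpha\}$ has finite measure, so $w_\delta\in L^1$. The function
\[
g_\delta:=\delta^{-1}(a_\delta-\Pi(a_\delta))=f-\eps w_\delta-G_\delta w_\delta
\]
satisfies $|g_\delta|\le\alpha$, and $g_\delta=\alpha\sgn w_\delta$ on $\Omega$. On $\Omega$ we multiply by $\overline{\sgn w_\delta}$ and take real parts. Outside $\Omega$ we use the triangle inequality. In both cases,
\[
|g_\delta|\le|f|+\delta^{-1}(|R_\delta w_\delta|-|w_\delta|).
\]
As $R_\delta$ is a contraction on $L^1$, we get $\|g_\delta\|_1\le\|f\|_1$. This gives both estimates of the lemma for $g_\delta$ and $w_\delta$.

\emph{Step 2: Passing to the limit.}
By accretivity, $\|G_\delta w_\delta\|_2\le\|f-g_\delta\|_2$, which is bounded in $\delta$. We also have $\Re\langle g_\delta-g_{\delta'},w_\delta-w_{\delta'}\rangle\ge0$. Writing $w_\delta=R_\delta w_\delta+\delta G_\delta w_\delta$ and using accretivity of $G$ again, we find
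\begin{align*}
\eps\|w_\delta-w_{\delta'}\|_2^2&\le-\Re\langle G_\delta w_\delta-G_{\delta'}w_{\delta'},\,w_\delta-w_{\delta'}\rangle\\
&\le-\Re\langle G_\delta w_\delta-G_{\delta'}w_{\delta'},\,\delta G_\delta w_\delta-\delta'G_{\delta'}w_{\delta'}\rangle .
\end{align*}
The right-hand side tends to zero as $\delta,\delta'\to0$. So $w_\delta$ and $R_\delta w_\delta$ converge in $L^2$ to the same limit $w$. Along a subsequence, $w_\delta\to w$ a.e.\ and $g_\delta\to g$ weakly. Since $G$ is weakly closed, $w\in\dom(G)$ and $f=g+(\eps+G)w$. The two estimates survive by weak lower semicontinuity and Fatou's lemma.
\end{proof}

\subsection{Tails along the flow}

\begin{lem}\label{lem:gain}
Let $|\Omega|<\infty$ and $0<\delta\le\frac14$. There is a set $\Omega^*\supseteq\Omega$ with $|\Omega^*|\le3\delta^{-1}|\Omega|$ such that
\[
\|\Dh z\|_{L^1(M\setminus\Omega^*)}\le8\,\delta^{1/2}\,|\Omega|^{1/2}\|\Dh z\|_2
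\]
for all $z\in\dom(\Dh)$ that vanish outside $\Omega$.
\end{lem}

\begin{proof}
Let
\[
\Omega^*:=\Omega\cup\Bigl\{x:\sup_{r>0}\fint_{-r}^r\one_\Omega(\theta_hx)\dd h>\delta\Bigr\}.
\]
The maximal ergodic theorem \cite{Kre}, applied in both directions of time, gives $|\Omega^*|\le(1+2\delta^{-1})|\Omega|$. By Lemma~\ref{lem:tail} it suffices to prove that
\begin{equation}\label{eq:gain}
\omega_{M\setminus\Omega^*}(x)\le8\,\delta^{1/2}\,\omega_{M\setminus\Omega}(x)\qquad(x\in\Omega).
\end{equation}
Let $x\in\Omega$. Suppose that $\theta_{h_0}x\notin\Omega^*$, and put $r=|h_0|>0$. The interval of radius $2r$ around $h_0$ contains $[-r,r]$. Hence the set of $h\in[-r,r]$ with $\theta_hx\in\Omega$ has measure at most $s:=4\delta r\le r$. So $\theta_hx\notin\Omega$ for at least half of all $h\in[-s,s]$, and
\[
\omega_{M\setminus\Omega}(x)\ge c_0\,s^{-1/2}=c_0(4\delta r)^{-1/2}.
\]
On the other hand, if $r_*$ is the infimum of all such $r$, then $\omega_{M\setminus\Omega^*}(x)\le4c_0r_*^{-1/2}$. These two bounds give \eqref{eq:gain}.
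\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $f\in L^1\cap L^2$ with $\|f\|_1=1$. We may assume $K>0$. The operators $T_\eps:=\D(\eps+G)^{-1}$ have $L^2$ norm at most $K$. As $\eps\to0$, $G(\eps+G)^{-1}$ converges strongly to the orthogonal projection onto $\overline{\ran}\,G=(\ker G)^\perp$. Hence $T_\eps f\to\D G^{-1}f$ in $L^2$, and it suffices to estimate $T_\eps f$ uniformly in $\eps$.

\emph{Step 1: Decomposing $f$ at all heights.}
Fix $\alpha>0$. For $k\ge0$, let $f=g_k+(\eps+G)w_k$ be the decomposition of Lemma~\ref{lem:obstacle} at height $\alpha_k=2^k\alpha$. Put
\[
z_k:=w_k-w_{k+1},\qquad\Omega_k:=\{w_k\ne0\}\cup\{w_{k+1}\ne0\}.
\]
Then $|\Omega_k|\le2/\alpha_k$, and both $z_k$ and $w_k$ vanish outside $\Omega_k$. Since $(\eps+G)z_k=g_{k+1}-g_k$,
\[
\|\D z_k\|_2\le3K\alpha_k^{1/2},\qquad\|\D w_k\|_2\le K(\|f\|_2+\alpha_k^{1/2}).
\]

\emph{Step 2: The exceptional set.}
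Apply Lemma~\ref{lem:gain} to $\Omega_k$ with $\delta_k=2^{-2-k/2}$, and let $F=M\setminus\bigcup_k\Omega_k^*$. Then
\[
|M\setminus F|\le\sum_k\frac{6}{\delta_k\alpha_k}\le\frac C\alpha .
\]
Moreover,
\[
\|\Dh z_k\|_{L^1(F)}\le CK2^{-k/4},\qquad\|\Dh w_k\|_{L^1(F)}\le CK2^{-k/4}\bigl(1+\alpha_k^{-1/2}\|f\|_2\bigr).
\]
Writing $w_0=z_0+\dots+z_{k-1}+w_k$ and letting $k\to\infty$, we obtain $\|\Dh w_0\|_{L^1(F)}\le CK$. By locality, $\nabla w_0=0$ a.e.\ on $F$.

\emph{Step 3: Conclusion.}
Since $T_\eps f=T_\eps g_0+\D w_0$,
\[
|\{|T_\eps f|>2K\alpha\}|\le|M\setminus F|+\frac{\|T_\eps g_0\|_2^2}{K^2\alpha^2}+\frac{\|\D w_0\|_{L^1(F)}}{K\alpha}\le\frac C\alpha .\qedhere
\]
\end{proof}

\subsection{Application to H\"ormander operators}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(5)}]
Let $A$ be real. We first show that $\cE_\lambda$ is a contraction on $L^1$, which gives $p_-(\cH)=1$.

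Let $f\in L^1\cap L^2$ be real. Then $u=\cE_\lambda f$ is real. Put $\varphi(s)=\tanh(s/\eps)$ and choose real $u_k\in C_c^\infty$ that converge to $u$ in $\EE$. By the chain rule and \eqref{eq:diff}, the functions $\varphi(u_k)$ are bounded in $\EE$, so they converge weakly to $\varphi(u)$. Since $X_0$ preserves $\mu$, we have $\int(X_0u_k)\varphi(u_k)=0$, and therefore $\langle X_0u,\varphi(u)\rangle=0$. Also $A\nabla u\cdot\nabla\varphi(u)\ge0$. Testing the equation for $u$ with $\varphi(u)$ gives $\int u\varphi(u)\le\|f\|_1$. Letting $\eps\to0$, we get $\|u\|_1\le\|f\|_1$. The same bound for complex $f$ follows from $|a|=\frac14\int_0^{2\pi}|\Re(e^{it}a)|\dd t$.

The formula
\[
(1+\delta\cH^{1/2})^{-1}=\frac2\pi\int_0^\infty\cE_{\delta s}\,\frac{\mathrm ds}{1+s^2}
\]
shows that the $m$-accretive operator $G=\cH^{1/2}$ has $L^1$-contractive resolvents as well. Functions $z\in\EE$ are absolutely continuous on almost every integral curve of $X_j$ for $j\ge1$, so $\nabla z=0$ a.e.\ on $\{z=0\}$. By part (1), Theorem~\ref{thm:free} applies with $K=\|\RH\|_{L^2\to L^2}$, and it gives the weak type bound. The $L^p$ bound follows by Marcinkiewicz interpolation for $p\le\frac32$, and then by the Riesz--Thorin theorem for $\frac32\le p\le2$.
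\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}[(1.)]
\item \textbf{Exponents above two:} We have not treated the Riesz transforms of general H\"ormander operators for $p>2$, nor the reverse inequality for $p<2$.
\item \textbf{General drifts:} Invariance of $\mu$ under $X_0$ is used for the definition of $\Dh$ and in Lemma~\ref{lem:gain}. What is the correct endpoint statement without it?
\item \textbf{Size of the $L^2$ constant:} For real coefficients, all our bounds are absolute multiples of $\|\RH\|_{L^2\to L^2}$. How does this norm depend on $m$ and on the step of the vector fields?
\end{enumerate}

\appendix

\section{Proof of the Poincar\'e inequalities}\label{app}

We prove Lemma~\ref{lem:poincare}. Both parts follow from one estimate. For $1\le p\le2$ and a ball $B$ of radius $r\le2\diam M$,
\begin{equation}\label{eq:flows}
\int_B|g-g_B|^p\lesssim\sum_{j=0}^m\fint_{|t|\le(\kappa r)^{[j]}}\int_{\kappa B}|g\circ e^{tX_j}-g|^p\dd\mu\dd t .
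\end{equation}

\emph{Step 1: Proof of \eqref{eq:flows}.}
Let $n=\dim M$, and let $Y_0,\dots,Y_m$ be bracket-generating fields on $\mathbb B$. By the usual proof of Chow's theorem, there are indices $j_1,\dots,j_n$ such that $t\mapsto e^{t_nY_{j_n}}\cdots e^{t_1Y_{j_1}}0$ has full rank at arbitrarily small points $t$. Append the same flows in reverse order. We obtain a composition $\Psi(t,y)$ of $2n$ flows and a small $t^*\in\R^{2n}$ such that $\Psi(t^*,y)=y$ and $\Psi(\cdot,0)$ is a submersion at $t^*$.

Let $I$ be a small box around $t^*$. There is $\eps>0$ such that for all $y\in\eps\mathbb B$, the image under $\Psi(\cdot,y)$ of Lebesgue measure on $I$ dominates a multiple of Lebesgue measure on $\eps\mathbb B$. Telescoping along the $2n$ flows, which have bounded Jacobians, gives
\begin{align*}
\int_{\eps\mathbb B}\int_{\eps\mathbb B}|g(y')-g(y)|^p\dd y'\dd y&\lesssim\int_I\int_{\eps\mathbb B}|g(\Psi(t,y))-g(y)|^p\dd y\dd t\\
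&\lesssim\sum_j\int_{|t|\le\eps'}\int_{\frac12\mathbb B}|g(e^{tY_j}y)-g(y)|^p\dd y\dd t,
\end{align*}
where $\eps'\le1$ is so small that these flows stay in $\mathbb B$.

The construction is stable under small $C^\infty$ perturbations of the fields. The systems in Theorem~\ref{thm:NSW} form a precompact family, and all their limits are bracket-generating. So $\eps$ and the constants can be chosen uniformly. Transporting the inequality by $\Phi$ proves \eqref{eq:flows} for $r<cr_0$.

In (C), chaining finitely many balls of a fixed radius gives the estimate for $B=M$. After increasing $\kappa$, this covers the remaining radii.

\emph{Step 2: Proof of \textup{(i)}.}
We may assume $r\le2\diam M$. For the relevant values of $t$, the flows have bounded Jacobians and map $\kappa B$ into $2\kappa B$. Insert $g\circ e^{tX_j}-g=\int_0^t(X_jg)\circ e^{sX_j}\dd s$ into \eqref{eq:flows} and replace $\kappa$ by $2\kappa$.

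\emph{Step 3: Proof of \textup{(ii)}.}
Again we may assume $r\le2\diam M$. Use the same identity for $j\ge1$, and \eqref{eq:modulus} for $j=0$. Then \eqref{eq:flows} gives $\|u-u_B\|_{L^p(B)}\lesssim r\|\D u\|_p$. Summing \eqref{eq:flows} over the balls $B_Q$ with $Q\in\square_\lambda$ gives in the same way
\[
\|u-S_\lambda u\|_p\lesssim\lambda\|\D u\|_p\qquad(\lambda\le r).
\]
Let $\lambda_k=\vartheta^kr$. The function $S_{\lambda_{k+1}}u-S_{\lambda_k}u$ is constant on each cube of $\square_{\lambda_{k+1}}$, and those cubes that meet $B$ have measure at least $c\,\vartheta^{kd}|B|$. Hence
\[
\|u-S_ru\|_{L^q(B)}\lesssim\sum_{k\ge0}(\vartheta^{kd}|B|)^{\frac1q-\frac1p}\,\vartheta^kr\,\|\D u\|_p\lesssim r|B|^{\frac1q-\frac1p}\|\D u\|_p .
\]
Finally, on $B$ we have $|S_ru-u_B|\lesssim\fint_{CB}|u-u_{CB}|\lesssim r|B|^{-1/p}\|\D u\|_p$. \qed

\end{document}
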